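\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\rd}{\partial}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\ls}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\NN}{\mathcal N}
\newcommand{\EE}{\mathcal E}
\newcommand{\bu}{\mathbf u}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\osc}{osc}
\newcommand{\pfstep}[1]{\smallskip\noindent{\it #1.}}

\begin{document}

\title[Concentration of energy in a viscous gas]{Concentration of energy at a point for the compressible Navier--Stokes equations without heat conduction}
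\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the three-dimensional Navier--Stokes equations for an ideal gas with constant viscosity, no heat conduction and no external force. We construct strong solutions for which all but an arbitrarily small fraction of the total energy collapses to one point in finite time. The initial velocity is smooth and the initial temperature is constant. The initial density lies in $W^{1,q}$ for every $q<\infty$ and is positive except at one point. If the bulk viscosity is positive, the density stays bounded up to the singular time.
\end{abstract}

\maketitle

\section{Introduction}

Consider a viscous ideal gas without heat conduction in a ball $B\subset\R^3$ centered at the origin. The density $\rho\geq0$, the velocity $\bu$ and the pressure $p\geq 0$ solve
\begin{equation}\label{eq:NS}
\begin{split}
\dot\rho+\rho\dv\bu&=0,\\
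\rho\dot\bu+\nabla p&=\mu\Delta\bu+(\mu+\lambda)\nabla\dv\bu,\\
\dot p+\gamma p\dv\bu&=(\gamma-1)\Phi,
\end{split}
\end{equation}
with $\bu=0$ on $\rd B$. Here $\dot f=\rd_tf+\bu\cdot\nabla f$, and $\Phi=\frac\mu2|\nabla\bu+\nabla\bu^T|^2+\lambda(\dv\bu)^2$ is the viscous heating. The temperature is $p/\rho$. We fix arbitrary constants
$$\mu>0,\qquad 2\mu+3\lambda\geq0,\qquad\gamma>1.$$
The system conserves the integral of the energy density
$$\EE=\frac12\rho|\bu|^2+\frac p{\gamma-1}.$$

We ask whether this energy can concentrate. \emph{If a solution is regular on $[0,T)$, can the measures $\EE(t)\ud x$ develop an atom as $t\to T$?} Such an atom is the most direct way for a weak solution to lose energy. For incompressible fluids, atoms have been excluded only under additional hypotheses \cite{CW,LS,Shv}. For compressible fluids, possible concentration of kinetic energy is an obstacle in the construction of weak solutions \cite{Hu,PW}. Even for spherically symmetric heat-conducting flows, the weak solutions of \cite{CHZ,HJ} are shown to satisfy the energy equation only away from the center.

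Compressible viscous flows are known to form singularities. The examples that have been described in detail are implosions, beginning with the work of Merle--Rapha\"el--Rodnianski--Szeftel \cite{MRRS}. There the density becomes infinite, but the energy of the collapsing core tends to zero. We are not aware of any regular solution of an unforced Navier--Stokes system whose energy develops an atom.

We show that for \eqref{eq:NS}, \textbf{atoms do form, and they can carry almost all of the energy}.

We work in the usual class of strong solutions. Suppose that $\rho_0,p_0\in W^{1,6}(B)$ are non-negative, that $\bu_0\in H^2\cap H^1_0(B)$, and that
\begin{equation}\label{eq:compat}
\nabla p_0-\mu\Delta\bu_0-(\mu+\lambda)\nabla\dv\bu_0=\sqrt{\rho_0}\,\mathbf g\quad\text{for some }\mathbf g\in L^2(B).
\end{equation}
Cho--Kim \cite{CK} proved that \eqref{eq:NS} then has a unique local solution with
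\begin{equation}\label{eq:strong}
\rho,p\in C_tW^{1,6},\quad\bu\in C_t(H^2\cap H^1_0)\cap L^2_tW^{2,6},\quad\rd_t\bu\in L^2_tH^1_0,\quad\sqrt\rho\,\rd_t\bu\in L^\infty_tL^2.
\end{equation}
Its time of existence is bounded below in terms of the above norms of the data and $\|\mathbf g\|_{L^2}$. Our main result is as follows.

\begin{theorem}\label{thm:main}
Let $E_0>0$ and $\eta\in(0,1)$. There are spherically symmetric data of total energy $E_0$, satisfying \eqref{eq:compat}, such that
\begin{itemize}
\item $\bu_0\in C^\infty(\overline B)$ vanishes on $\rd B$ and near the origin,
\item $\rho_0\in W^{1,q}(B)$ for all $q<\infty$, and $\rho_0$ is smooth and positive on $\overline B\setminus\{0\}$,
\item $p_0/\rho_0$ is a positive constant.
\end{itemize}
The corresponding strong solution has a finite maximal time of existence $T$, and it has the following properties.
\begin{enumerate}
\item\label{part1} (Concentration of energy) For every $\sigma\in(0,\frac13)$,
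$$\liminf_{t\to T}\int_{|x|\leq(T-t)^\sigma}\EE(t,x)\ud x\geq(1-\eta)E_0.$$
\item\label{part2} (Formation of an atom) As $t\to T$, $(\rho,\bu,p)$ converges locally uniformly on $\overline B\setminus\{0\}$. If $\EE(T)$ is the energy density of the limit, then, in the sense of measures,
$$\EE(t)\ud x\rightharpoonup\EE(T)\ud x+E_*\delta_0,\qquad E_*\geq(1-\eta)E_0.$$
\item\label{part3} (Blow-up rate) The velocity satisfies
$$\lim_{t\to T}\frac{\log\|\bu(t)\|_{L^\infty}}{\log\frac1{T-t}}=\frac23.$$
\item\label{part4} (Boundedness of the density) If $2\mu+3\lambda>0$, then $\rho$ is bounded on $[0,T)\times B$.
\end{enumerate}
\end{theorem}

The finiteness of $T$ is Proposition~\ref{prop:closing}. Parts \eqref{part1}--\eqref{part3} follow from Proposition~\ref{prop:concentration}, and part \eqref{part4} is Proposition~\ref{prop:density}.

\begin{remark}[Loss of energy]
The state reached at time $T$ has energy at most $\eta E_0$. Thus conservation of energy fails at the first singular time, although viscosity acts everywhere and the heat it produces is included in $\EE$.
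\end{remark}

\begin{remark}[Scope of the theorem]
The density $\rho_0$ vanishes at the origin. It is H\"older continuous of every order less than one, but it is not Lipschitz. The pressure is bounded before time $T$, but we make no such claim for the temperature near the origin. The theorem does not decide the question for smooth positive densities, or for heat-conducting, barotropic or incompressible fluids.
\end{remark}

\subsection{Ideas of the proof}

\subsubsection{A chain of elastic collisions}
A body of mass $M_k$ that collides elastically with a resting body of mass $M_{k+1}=\beta M_k$ passes on the fraction
$$\frac{4\beta}{(1+\beta)^2}=1-\Big(\frac{1-\beta}{1+\beta}\Big)^2$$
of its energy. If $1-\beta$ is of order $k^{-2/3}$, the masses tend to zero while the losses are summable. A fixed amount of energy then passes through infinitely many bodies. This feature of collision chains is well known in mechanics; see \cite{Atk,HH}.

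\subsubsection{Realizing the chain in a gas}
Our bodies are thin concentric shells of radii $R_k=e^{-k^{1/3}}$, separated by much lighter gas. When one shell approaches the next, viscosity heats the gas between them. This gas is then compressed almost adiabatically and acts as a spring.

A shell of unit energy has speed of order $M_k^{-1/2}$, so the Reynolds number of a collision is $M_k^{1/2}R_k^{-2}$. The fraction of the energy left behind as heat is of the order of its inverse. We take $M_k=k^{2N}R_k^4$ with $N$ large, which makes these losses summable too. Since $M_k\ll R_k^3$, there is room for shells of relative thickness $e^{-k^{1/4}}$ whose density still tends to zero at the origin.

\subsubsection{Why the errors do not accumulate}
A stability estimate that loses a constant factor at each collision would be useless here. Instead, we bound the errors in each layer by the thinness of that layer. Polynomial bounds in $k$ for the rescaled solution imply, by local parabolic estimates, that the shells obey ordinary differential equations up to errors $e^{-ck^{1/4}}$. These equations give back the polynomial bounds.

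Two further estimates complete the argument. First, the shells must stay thin. A direct Gr\"onwall argument loses the exponential of the Reynolds number. We use an enthalpy adapted to the pressure in the two neighboring gaps, which loses only a power of $k$. Second, viscous stresses propagate with infinite speed and could disturb the inner shells before their turn. This is excluded by a maximum principle for the effective pressure $p-(2\mu+\lambda)\dv\bu$.

\subsection{Related works}

\subsubsection{Concentration of energy}
For incompressible flows, the limiting energy measure at a singular time was studied by Shvydkoy \cite{Shv} and Leslie--Shvydkoy \cite{LS}. Chae--Wolf \cite{CW} excluded atoms for Type~I singularities of the Euler equations. Some consequences of a hypothetical atom for the Navier--Stokes equations are derived in \cite{Hua}. For barotropic flows, the concentration set of approximate solutions is estimated in \cite{Hu,PW}.

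\subsubsection{Implosions}
The construction of \cite{MRRS} has been extended to other adiabatic exponents \cite{BCG,SWWZ}, to non-radial data \cite{CGSS} and to degenerate viscosities \cite{CLZ}. Implosions for the full Euler and Navier--Stokes systems are constructed in \cite{CSV} and \cite{Full}, respectively. Jenssen \cite{Jen} studies affine Euler flows in which mass accumulates at a point. Our solutions are not modeled on an imploding Euler profile.

\subsubsection{Gases without heat conduction}
Xin \cite{Xin} and Xin--Yan \cite{XY} proved that smooth solutions cannot be global when the gas is surrounded by vacuum. These arguments are by contradiction and do not describe the singularity. Continuation criteria for strong solutions are given in \cite{HX,Zho}. The effective pressure and the energy estimate for $\dot\bu$ that we use are standard tools, for which we refer to Hoff \cite{Hoff}.

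\subsubsection{Cascades}
Zababakhin \cite{Zab} proposed alternating heavy and light layers as a means of amplifying shock waves. Blow-up by an engineered transfer of energy from each scale to the next appears in Tao's work on an averaged Navier--Stokes equation \cite{Tao}.

\subsection{Outline of the paper}
\textbf{Section~\ref{sec:notations}} fixes the notation. \textbf{Section~\ref{sec:prelim}} collects general facts on symmetric solutions and defines the data. In \textbf{Section~\ref{sec:reduction}}, we state the bootstrap assumptions and derive the equations for the shells. \textbf{Section~\ref{sec:collision}} treats one collision, and \textbf{Section~\ref{sec:cell}} follows one layer for all later times. The theorem is proved in \textbf{Section~\ref{sec:conclusion}}.

\section{Notations}\label{sec:notations}

\subsection*{Radial variables}
All solutions are spherically symmetric; this property is propagated by uniqueness. Write $\bu=u(t,r)x/r$, and set
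$$y=\frac{r^3}3,\qquad m=\int_0^y\rho\ud y.$$
Thus $\mathrm dy$ and $\mathrm dm$ are volume and mass divided by $4\pi$, and $\dot m=0$. Define
$$\nu=2\mu+\lambda>0,\qquad d=\dv\bu,\qquad w=\frac ur,\qquad P=p-\nu d,\qquad A=r^2\dot u.$$
The Jacobian $J$ of the flow solves $\dot J=dJ$ with $J=1$ at $t=0$. Hence $\rho J$ is constant along particle paths.

\subsection*{Scaling}
The system \eqref{eq:NS} is invariant under
\begin{equation}\label{eq:scaling}
(\rho,\bu,p)\mapsto(L^2\tau^{-1}\rho,\ \tau L^{-1}\bu,\ \tau p)(\tau t,Lx),\qquad L,\tau>0.
\end{equation}
This multiplies the total energy by $\tau L^{-3}$. For given $\eta$, it therefore suffices to prove Theorem~\ref{thm:main} for one ball and one value of $E_0$.

\subsection*{Parameters}
Let
$$N=10\gamma,\qquad N_*=\frac{2N\gamma}{\gamma-1}+2,$$
and let $n$ be a large integer. The positive constants $c$, $C$ and those implicit in $\ls$ and $O(\cdot)$ depend only on $\mu,\lambda,\gamma$. The symbol $o(1)$ denotes a quantity that tends to zero as $n\to\infty$, uniformly in time and in all indices $\geq n$. For $j\geq n$, set
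\begin{gather*}
R_j=e^{-j^{1/3}},\qquad h_j=e^{-j^{1/4}},\qquad\omega_j=\tfrac13(R_j^3-R_{j+1}^3),\qquad\ep_j=\omega_jR_j^{-3},\\
M_j=j^{2N}R_j^4,\qquad V_j=M_j^{-1/2},\qquad\tau_j=\frac{\omega_j}{R_j^2V_j}=\ep_jj^NR_j^3.
\end{gather*}
Then $\ep_j=(\frac13+o(1))j^{-2/3}$, and
\begin{equation}\label{eq:ratios}
\frac{M_{j+1}}{M_j}=1-\frac{\frac43+o(1)}{j^{2/3}},\qquad\frac{\tau_{j+1}}{\tau_j}=1-\frac{1+o(1)}{j^{2/3}},\qquad\sum_{i\geq j}\tau_i\ls j^{2/3}\tau_j.
\end{equation}
The last bound follows by summing $i^{2/3}\tau_i-(i+1)^{2/3}\tau_{i+1}=(1+o(1))\tau_i$. We take $B$ to be the ball of radius $R_n$.

\subsection*{Cells, shells and gaps}
Let $X_j(t)$ be the radius of the particles that start at radius $R_j$. In particular $X_n\equiv R_n$. Put $\ell_j=h_j(R_j-R_{j+1})$.

The \emph{cell} $C_j=\{X_{j+1}\leq r\leq X_j\}$ has two parts. The \emph{shell} $S_j$ consists of the particles that start in $\{R_j-\ell_j\leq r\leq R_j\}$, and the \emph{gap} $G_j$ is the closure of the rest. The ball enclosed by $S_j$ is denoted by $D_j$; it contains $G_j$ and all $C_i$ with $i>j$. Define
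\begin{gather*}
v_j=-\dot X_j,\qquad a_j=X_j^2,\qquad W_j=\int_{C_j}\ud y,\qquad\Gamma_j=\sup_{C_j}(|\nabla\bu|+p),\\
e_j=\frac1{\gamma-1}\int_{C_j}p\ud y,\qquad P_j=\frac1{W_j}\int_{C_j}P\ud y,\qquad K_j=e_jW_j^{\gamma-1}.
\end{gather*}
These quantities satisfy the exact identities
\begin{equation}\label{eq:exact}
\dot W_j=a_{j+1}v_{j+1}-a_jv_j,\qquad W_jP_j=(\gamma-1)e_j-\nu\dot W_j.
\end{equation}
We set $P_{n-1}:=P_n$.

\subsection*{Units}
In \emph{$j$-units}, time is measured in multiples of $\tau_j$, velocity in multiples of $V_j$, the areas $a_i$ in multiples of $R_j^2$, and volume in multiples of $\omega_j$. The quantities $p$, $P$, $\nabla\bu$ are measured in multiples of $\tau_j^{-1}$, and energy in multiples of $\omega_j/\tau_j=j^{-N}$.

The identities \eqref{eq:exact} keep their form in these units. Passing from $j$-units to $(j+1)$-units changes each quantity by a factor $1+O(j^{-2/3})$. As long as $X_j$ and $X_{j+1}$ are comparable to $R_j$, we have in $j$-units
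\begin{equation}\label{eq:geometry}
|\dot a_j|\ls\ep_j|v_j|,\qquad0\leq a_j-a_{j+1}\ls\ep_jW_j.
\end{equation}

\section{Symmetric solutions and the initial data}\label{sec:prelim}

Two consequences of \eqref{eq:strong} will be used without comment. On compact subintervals of the interval of existence, $\dot\bu\in L^2_tH^1_0$ and $\nabla\bu\in L^4_tL^\infty$. The second follows from $\|f\|_{L^\infty}^2\leq C_B\|f\|_{L^6}\|f\|_{W^{1,6}}$.

\subsection{Radial identities}

\begin{lemma}\label{lem:radial}
We have $d=\rd_y(r^2u)$, $\rd_ru=d-2w$, and
\begin{gather}
\Phi=\nu d^2-8\mu dw+12\mu w^2=\nu d^2-4\mu\,\rd_y(ru^2),\label{eq:Phi}\\
A=-r^4\rd_mP,\qquad\dot P=Q-\nu\rd_yA,\qquad\ddot u=-r^2\rd_m\dot P+2w\dot u,\label{eq:P}\\
\dot p\leq C(P^2+w^2),\label{eq:p.upper}
\end{gather}
where $|Q|\ls(|\nabla\bu|+p)^2$. On any ball centered at the origin, $\sup|\nabla\bu|\ls\sup(|P|+p)$.
\end{lemma}

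\begin{proof}
The matrix $\nabla\bu$ is symmetric with eigenvalues $\rd_ru,w,w$, which gives \eqref{eq:Phi}. Since $\bu$ is curl-free, the momentum equation reads $\rho\dot u=-\rd_rP$. This is the first identity in \eqref{eq:P}, and its material derivative is the third. The second follows from $\dot d=\rd_yA-|\nabla\bu|^2$, with
$$Q=-\gamma pd+(\gamma-1)\Phi+\nu|\nabla\bu|^2.$$

Substituting $\nu d=p-P$ in the pressure equation gives
$$\dot p=-\nu^{-1}(p-P)\big(p+(\gamma-1)P+8(\gamma-1)\mu w\big)+12(\gamma-1)\mu w^2.$$
The coefficient of $p^2$ is negative, so Young's inequality yields \eqref{eq:p.upper}. The last assertion follows from $w=\frac1{3y}\int_0^yd\ud y$.
\end{proof}

\begin{lemma}[Maximum principle]\label{lem:max}
Let $D$ be a centered ball that moves with the flow. Suppose that $|P|\leq b_0$ in $D$ at time $s$, and on $\rd D$ during $[s,t]$. Then
$$\sup_D|P(t)|\leq b(t):=b_0+\int_s^t\sup_D|Q|\ud t'.$$
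\end{lemma}

\begin{proof}
Let $f=(P-b)_+$, which vanishes on $\rd D$. Since $A\rd_yP=-\rho\dot u^2$, equation \eqref{eq:P} gives
$$\frac12\frac{\mathrm d}{\mathrm dt}\int_Df^2\ud y=-\nu\int_{D\cap\{f>0\}}\dot u^2\ud m+\int_D(Q-\dot b)f\ud y+\frac12\int_Dd\,f^2\ud y.$$
The first two terms on the right are non-positive, so $f=0$ by Gr\"onwall's inequality. The same argument applies to $-P$.
\end{proof}

The next lemma is a weak form of the known continuation criteria; compare \cite{HX,Zho}.

\begin{lemma}[Continuation]\label{lem:continuation}
If the maximal time $T$ is finite, then $\nabla\bu\notin L^4(0,T;L^\infty)$.
\end{lemma}

\begin{proof}
Suppose otherwise. The transport equations show that $\rho$ and $p$ are bounded, so $Q\in L^2(0,T;L^\infty)$. Testing the last equation of \eqref{eq:P} with $\dot u$ gives
$$\frac{\mathrm d}{\mathrm dt}\int\dot u^2\ud m+\nu\int(\rd_yA)^2\ud y\ls\int Q^2\ud y+\|\nabla\bu\|_{L^\infty}\int\dot u^2\ud m.$$
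The field $\dot\bu$ is curl-free, vanishes on $\rd B$, and has divergence $\rd_yA$. Hence $\sqrt\rho\,\dot\bu\in L^\infty_tL^2$ and $\dot\bu\in L^2_tL^6$ up to time $T$.

Elliptic regularity bounds $\|\bu\|_{W^{2,s}}$ by $\|\rho\dot\bu\|_{L^s}+\|\nabla p\|_{L^s}$ for $s=2,6$. Differentiating the transport equations, we find that $F=\|\nabla\rho\|_{L^6}+\|\nabla p\|_{L^6}$ satisfies
$$F'\leq C'(1+\|\nabla\bu\|_{L^\infty})(F+\|\dot\bu\|_{L^6}),$$
with $C'$ depending on the solution. Thus $F$ and $\|\bu\|_{H^2}$ are bounded. Condition \eqref{eq:compat} holds at almost every time with $\mathbf g=-\sqrt\rho\,\dot\bu$. The local existence theorem now extends the solution beyond $T$, a contradiction.
\end{proof}

\subsection{The initial data}

Fix $\varphi\in C_c^\infty((0,1))$ with $0\leq\varphi\leq1$ and $\varphi=1$ on $[\frac13,\frac23]$. Define
$$\rho_0=p_0=r^2+\sum_{j\geq n}c_j\,\varphi^2\Big(\frac{R_j-r}{\ell_j}\Big),$$
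where $c_j$ is chosen so that the $j$-th summand has integral $M_j$ with respect to $\mathrm dy$. Then $c_j$ is comparable to $M_j/(h_j\omega_j)$.

Let $\zeta_j$ be a smooth non-decreasing function of $r$, equal to $0$ for $r\leq R_j-\frac23\ell_j$ and to $1$ for $r\geq R_j-\frac13\ell_j$, with $|\zeta_j'|\ls\ell_j^{-1}$. Define
$$d_0=\alpha_+\zeta_{n+1}-\alpha_-(\zeta_{n+2}-\zeta_{n+1}),\qquad r^2u_0=\int_0^yd_0\ud y.$$
We choose $\alpha_\pm$ so that $u_0(R_{n+1})=-V_{n+1}$ and $u_0(R_n)=0$. In $(n+1)$-units these conditions read
$$(1+O(h_n))\alpha_--O(h_n)\alpha_+=1,\qquad\alpha_+\omega_n/\omega_{n+1}=1,$$
so $\alpha_\pm=1+o(1)$. Thus $S_{n+1}$ is launched inward, and the gas in $D_{n+2}$ is at rest.

\begin{lemma}\label{lem:data}
The data have the regularity stated in Theorem~\ref{thm:main} and satisfy \eqref{eq:compat}. Moreover:
\begin{enumerate}
\item[(a)] $\int\EE(0)\ud y=\frac12+o(1)$.
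\item[(b)] The mass of $G_j$ is $O(R_jM_j)$, and the mass of $S_j$ is $(1+O(R_j))M_j$.
\item[(c)] After the rescaling \eqref{eq:scaling} with $(L,\tau)=(R_j,\tau_j)$, we have at $t=0$
$$\int_{C_j}P^2\ud y+\int_{C_j}\dot u^2\ud m\ls1.$$
\end{enumerate}
\end{lemma}

\begin{proof}
On $C_j$ we have
\begin{equation}\label{eq:rho0}
\rho_0\ls j^Ch_j^{-1}R_j,\qquad|\nabla\rho_0|\ls j^Ch_j^{-2},\qquad\frac{|\nabla\rho_0|^2}{\rho_0}\ls j^Ch_j^{-3}R_j^{-1}.
\end{equation}
The factor $j^Ch_j^{-3}$ grows more slowly than any negative power of $R_j$. Hence $\rho_0\in W^{1,q}$ for all $q<\infty$ and $\nabla p_0/\sqrt{\rho_0}\in L^2$. Since $\bu_0$ is smooth and vanishes near the origin, \eqref{eq:compat} follows.

The term $r^2$ contributes mass at most $R_j^5$ to $C_j$, which gives (b). For (a), note that $u_0=-V_{n+1}(1+O(h_n))$ on $S_{n+1}$, that $|u_0|\ls h_nV_{n+1}$ on $S_n\cup S_{n+2}$, and that $|u_0|\ls V_{n+1}$ everywhere. The gaps and the internal energy contribute $o(1)$.

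For (c), recall that $\dot u^2\ud m=\rho^{-1}|\rd_rP|^2\ud y$. The rescaled $P$ is bounded. The rescaling multiplies $\int\rho_0^{-1}|\rd_rp_0|^2\ud y$ by $\tau_j^3R_j^{-3}\leq1$, so this contribution is bounded by \eqref{eq:rho0}. The function $\rd_rd_0$ is non-zero only for $j=n+1,n+2$. After rescaling it has size $O((h_j\ep_j)^{-1})$, on a set of volume $O(h_j\ep_j)$ where the density is at least $cj^N/(h_j\ep_j^2)$. Its contribution is $O(\ep_jj^{-N})$.
\end{proof}

\section{Reduction to a chain of ordinary differential equations}\label{sec:reduction}

\subsection{Bootstrap assumptions}

Let $T\in(0,\infty]$ be the maximal time of existence. Set $t_j=0$ for $j\leq n+1$. For $k\geq n+1$, define
$$t_{k+1}=\inf\{t\in(t_k,T):W_{k+1}(t)\leq\tfrac12\omega_{k+1}\},$$
with $\inf\emptyset=\infty$. We call $[t_k,t_{k+1}]$ \emph{stage $k$}. It will contain the collision of $S_k$ with $S_{k+1}$.

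Until the end of Section~\ref{sec:cell}, we fix a finite $T_b\leq T$. We assume that for every $j\geq n$, the following hold on $[0,T_b)$ in $j$-units:
\begin{gather}
\tfrac12\leq X_j/R_j\leq2,\qquad j^{-N_*}\leq W_j\leq j,\tag{B1}\label{B1}\\
\int_{S_j}\ud y\leq h_j^{1/2},\tag{B2}\label{B2}\\
\|\Gamma_j\|_{L^4(I)}\leq j^{N_*}\quad\text{for every interval $I$ with $|I|\leq1$},\tag{B3}\label{B3}\\
|P_j|\leq j\quad\text{and}\quad W_j\geq\tfrac14\quad\text{for }t\notin(t_j,t_{j+1}).\tag{B4}\label{B4}
\end{gather}

\subsection{Local energy estimates}

\begin{proposition}\label{prop:local}
Fix $j\geq n$ and rescale by \eqref{eq:scaling} with $(L,\tau)=(R_j,\tau_j)$. On every compact interval $I\subset[0,T_b)$ of length at most $1$,
$$\sup_I\int_{C_j}\dot u^2\ud m+\int_I\int_{C_j}(\rd_yA)^2\ud y\ud t\ls j^C.$$
\end{proposition}

\begin{proof}
Let $b_i$ denote any quantity of the form $Cj^C\exp(Cn^{-2/3}|i-j|)$. The rescaled radius, volume, mass and time scale of $C_i$, and their inverses, are bounded by $b_i$. By \eqref{B3}, so is $\int\Gamma_i^4\ud t$ over any interval of length at most $3$. Write $Y_i=\int_{C_i}\dot u^2\ud m$. By Lemma~\ref{lem:data}, we also have $\int_{C_i}P^2\ud y+Y_i\leq b_i$ at $t=0$.

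\pfstep{Step~1: The time integral of $Y_i$}
Let $\chi$ be a piecewise linear function of $m$, equal to $1$ on $C_i$ and decreasing to $0$ across each adjacent cell. Multiply the equation for $\dot P$ by $\chi^2P$. Since $A=0$ on $\rd B$, we obtain
$$\frac12\frac{\mathrm d}{\mathrm dt}\int\chi^2P^2\ud y+\nu\int\chi^2\dot u^2\ud m=2\nu\int\chi(\rd_m\chi)Pr^2\dot u\ud m+\int\chi^2\Big(PQ+\frac12dP^2\Big)\ud y.$$
The right side is at most
$$\frac\nu2\int\chi^2\dot u^2\ud m+b_i\sum_{|i'-i|\leq1}(1+\Gamma_{i'}^4).$$
Let $I'$ be an interval of length at most $2$. If $\inf I'\geq1$, multiply by a Lipschitz cutoff in time that vanishes at $\inf I'-1$, and integrate. Otherwise, integrate from $t=0$. In both cases,
\begin{equation}\label{eq:Y.integral}
\int_{I'}Y_i\ud t\leq b_i.
\end{equation}

\pfstep{Step~2: The supremum of $Y_j$}
Let $\chi_i=e^{-c_*|i-j|}$, with a small constant $c_*$ to be chosen. Now let $\chi$ be affine in $y$ on each cell, with $\chi(X_i)=\chi_i$. On $C_i$ we have
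$$|\rd_y\chi|\ls c_*\chi_i/W_i,\qquad|\dot\chi|\ls\Gamma_i\chi_i.$$
By \eqref{eq:P}, the quantity $Y=\int\chi^2\dot u^2\ud m$ satisfies
$$\frac12Y'=\int(Q-\nu\rd_yA)\big(\chi^2\rd_yA+2\chi(\rd_y\chi)A\big)\ud y+\int(2w\chi^2+\chi\dot\chi)\dot u^2\ud m.$$
To justify this identity down to $t=0$, first cut off $\chi$ in a cell $C_{i_0}$. Away from the origin $\rho$ is bounded below, $\dot u\in L^2_tH^1$ and $\ddot u\in L^2_tH^{-1}$, so the usual energy identity applies. By \eqref{eq:strong} and \eqref{eq:A.sup} below, the contribution of $C_{i_0}$ tends to zero as $i_0\to\infty$.

Comparing $A$ with its mean with respect to $\mathrm dm$ gives
\begin{equation}\label{eq:A.sup}
\sup_{C_i}A^2\leq b_iY_i+2W_i\int_{C_i}(\rd_yA)^2\ud y.
\end{equation}
Consequently,
$$\int_{C_i}(\rd_y\chi)^2A^2\ud y\ls c_*^2\chi_i^2\Big(b_iY_i+\int_{C_i}(\rd_yA)^2\ud y\Big).$$
We fix $c_*$ so small that the last term can be absorbed. Then
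$$Y'+\frac\nu2\int\chi^2(\rd_yA)^2\ud y\leq\sum_i\chi_i^2b_i\big(\Gamma_i^4+(1+\Gamma_i)Y_i\big).$$

Multiply by $\psi^2$, where $\psi$ is a time cutoff for $I$ as in Step~1, or $\psi=1$ if we integrate from $t=0$. By the Cauchy--Schwarz inequality and \eqref{eq:Y.integral},
$$\int\psi^2\chi_i^2\Gamma_iY_i\ud t\ls(\sup\psi^2Y)^{1/2}\chi_i\int\Gamma_iY_i^{1/2}\ud t\leq(\sup\psi^2Y)^{1/2}\chi_ib_i.$$
For large $n$ we have $\sum_i\chi_ib_i\ls j^C$. Therefore
$$\sup\psi^2Y+\iint\psi^2\chi^2(\rd_yA)^2\ud y\ud t\ls j^C\big(1+(\sup\psi^2Y)^{1/2}\big),$$
and the proposition follows.
\end{proof}

\subsection{The equations for the shells}

In $j$-units, we write $\NN$ for any function of time such that
$$\|\NN\|_{L^2(I)}\ls e^{-cj^{1/4}}$$
on every interval $I\subset[0,T_b)$ of length at most $1$. If the function also depends on a particle, we first take the supremum of its absolute value over the particles in question. This class is stable under multiplication by $j^C$.

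\begin{proposition}\label{prop:chain}
In $j$-units, $\osc_{C_j}P\ls j^C$, and at all times
\begin{equation}\label{eq:gap}
\sup_{G_j}|P-P_j|\ls e^{-cj^{1/4}}.
\end{equation}
For a particle in $S_j$, let $\theta\in[0,1]$ be the fraction of the mass of $S_j$ that lies at smaller radii. Then on $S_j$,
\begin{equation}\label{eq:shell}
u=-v_j+\NN,\qquad P=\theta P_{j-1}+(1-\theta)P_j+\NN,
\end{equation}
and the last remainder is also $O(e^{-cj^{1/4}})$ in $L^4(I)$. Finally,
\begin{align}
\dot v_j&=j^{-N}a_j(P_{j-1}-P_j)+\NN,\label{eq:v}\\
\dot e_j&=-P_j\dot W_j+O\big(\ep_j(v_j^2+v_{j+1}^2)\big)+\NN,\label{eq:e}\\
\dot K_j&=\nu W_j^{\gamma-2}\dot W_j^2+O\big(\ep_jW_j^{\gamma-1}(v_j^2+v_{j+1}^2)\big)+\NN.\label{eq:K}
\end{align}
\end{proposition}

\begin{proof}
The normalization of Proposition~\ref{prop:local} differs from $j$-units only by factors between $j^{-C}$ and $j^C$. We use it to estimate the remainders.

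Since $\rd_mP=-\dot u/r^2$, the oscillation of $P$ over a subinterval of $C_j$ of mass $M'$ is $O(j^C\sqrt{M'})$. This bounds $\osc_{C_j}P$. It also gives $\osc_{G_j}P\ls j^CR_j^{1/2}$, by Lemma~\ref{lem:data}(b). The shell occupies at most the fraction $j^{N_*}h_j^{1/2}$ of the volume of the cell, so \eqref{eq:gap} follows.

On $S_j$ we have $r=X_j(1+O(h_j^{1/2}))$. Together with \eqref{B3}, this gives $u=-v_j+\NN$. By Proposition~\ref{prop:local} and \eqref{B2}, we have $A=A(X_j)+\NN$ on $S_j$, and $\|A(X_j)\|_{L^2(I)}\ls j^C$ by \eqref{eq:A.sup}. Hence
\begin{equation}\label{eq:slope}
\rd_mP=-X_j^{-4}A(X_j)+\NN\quad\text{on }S_j.
\end{equation}
For $j>n$, the values of $P$ at the outer and inner edges of $S_j$ are $P_{j-1}+\NN$ and $P_j+\NN$, by \eqref{eq:gap}. Integrating \eqref{eq:slope} in $m$ gives \eqref{eq:shell}. It also gives \eqref{eq:v}, since $A(X_j)=-X_j^2\dot v_j$ and $R_j^2/(M_jV_j)=j^{-N}$. For $j=n$, both statements follow from $A(X_n)=0$. The remainder for $P$ is $O(j^C)$ at all times, so its $L^4$ bound follows by interpolation.

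By the pressure equation and \eqref{eq:Phi}, we have in the original variables
$$\dot e_j=\int_{C_j}(\Phi-pd)\ud y=-P_j\dot W_j-4\mu\big[ru^2\big]_{X_{j+1}}^{X_j}-\int_{C_j}(P-P_j)\,d\ud y.$$
In $j$-units the boundary term carries a factor $\ep_j$. The last integral is $\NN$, by \eqref{eq:gap}, \eqref{B2} and \eqref{B3}. This proves \eqref{eq:e}, and \eqref{eq:K} follows from \eqref{eq:e} and \eqref{eq:exact}.
\end{proof}

\section{Analysis of one collision}\label{sec:collision}

We say that $(\mathrm H_k)$ holds if, at time $t_k$ and in $k$-units,
\begin{gather}
|v_k-1|\leq\sum_{n<i<k}i^{-5/4},\qquad|v_{k+1}|\leq k^{-2},\label{H1}\\
W_k\in\{\tfrac12,1\},\qquad|W_{k+1}-1|\leq n^{-1/4},\qquad e_k\leq\bar e,\qquad e_{k+1}\leq1,\label{H2}\\
\max(|P|,p)\leq k^{-3}\quad\text{and}\quad|\log J|\leq\sum_{n<i<k}i^{-2}\quad\text{on }D_{k+1}.\label{H3}
\end{gather}
The constant $\bar e\geq1$ depends only on $\mu,\lambda,\gamma$ and is fixed in Step~2 below. The initial data satisfy $(\mathrm H_{n+1})$.

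\begin{proposition}\label{prop:collision}
Let $k\geq n+1$. Suppose that $t_k<T_b$ and that $(\mathrm H_k)$ holds. Then, in $k$-units, the interval $I=[t_k,t_{k+1}]\cap[0,T_b)$ has length at most $2$, and the following hold on $I$.
\begin{enumerate}
\item[(a)] On $D_{k+2}$, we have $|\nabla\bu|+p\ls k^{-3}$ and $J=1+o(1)$.
\item[(b)] For $k\leq i\leq k+3$, we have $a_i=1+o(1)$ and $|v_i|\leq2$. For $i=k+1,k+2$, we have $\frac12-o(1)\leq W_i\ls1$ and $e_i\ls1$.
\item[(c)] $K_k\ls1$, $\ k^{-N/(\gamma-1)}\ls W_k\ls1$, and $\int_IW_k^{-1}\ud t\ls\log k$.
\item[(d)] $v_k+v_{k+1}=1+o(1)$ and $\int_{t_k}^tv_k\ud t'\geq-o(1)$. For $t\leq t_k+\frac14$, we have $v_k=1+o(1)$.
\end{enumerate}
If $t_{k+1}<T_b$, then $t_{k+1}-t_k\geq\frac12$, the hypothesis $(\mathrm H_{k+1})$ holds, and
\begin{equation}\label{eq:residual}
W_k(t_{k+1})=\tfrac12+o(1),\qquad v_k(t_{k+1})=\big(\tfrac23+o(1)\big)k^{-2/3}.
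\end{equation}
\end{proposition}

\begin{proof}
We use $k$-units and translate time so that $t_k=0$. We work on $[0,t^\sharp)$, where $t^\sharp=\min(t_{k+1},T_b,3)$. By \eqref{B4},
\begin{equation}\label{eq:neighbors}
|P_i|\ls k\quad\text{for }i=k-1,\,k+1,\,k+2,\,k+3.
\end{equation}

\pfstep{Step~1: The region ahead of the collision}
By \eqref{H3} and Lemma~\ref{lem:radial}, the initial values of $v_{k+2}$ and $v_{k+3}$ are $O(\ep_k^{-1}k^{-3})=O(k^{-7/3})$. By \eqref{eq:v} and \eqref{eq:neighbors}, their derivatives are $O(k^{1-N})$ in $L^1$. Using \eqref{eq:exact} and \eqref{eq:geometry}, we get
$$|v_{k+2}|+|v_{k+3}|+|\dot W_{k+2}|\ls k^{-7/3},\qquad\int|\ddot W_{k+2}|\ud t\ls k^{-5},\qquad W_{k+2}=1+O(n^{-2/3}).$$
Differentiating the second identity in \eqref{eq:exact} and using \eqref{eq:e} gives
$$W_{k+2}\dot P_{k+2}=-\gamma P_{k+2}\dot W_{k+2}-\nu\ddot W_{k+2}+O(k^{-5})+\NN.$$
Since $|P_{k+2}(0)|\leq k^{-3}$, it follows that $|P_{k+2}|\leq k^{-3}+O(k^{-5})$. In particular $e_{k+2}=o(1)$, by \eqref{eq:exact}. By \eqref{eq:gap}, we also have $|P|\leq k^{-3}+O(k^{-5})$ on $\rd D_{k+2}$.

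Let $F(t)=\int_0^t\sup_{D_{k+2}}(|P|+p)^2\ud t'$. Lemmas~\ref{lem:radial} and \ref{lem:max} give
$$\max(|P|,p)\leq k^{-3}+O(k^{-5})+CF(t)\quad\text{on }D_{k+2}.$$
Thus $F'\ls(k^{-3}+F)^2$, and so $F\ls k^{-6}$. We conclude that
$$\max(|P|,p)\leq k^{-3}\big(1+O(k^{-2})\big)\quad\text{on }D_{k+2},$$
and that $\log J$ changes there by $O(k^{-3})$. This proves (a).

Conversion to $(k+1)$-units multiplies pressures by $\tau_{k+1}/\tau_k\leq1-\frac12k^{-2/3}$. Hence \eqref{H3} holds with $k+1$ in place of $k$. We have also obtained the bounds on $v_{k+2}$, $W_{k+2}$ and $e_{k+2}$ required in $(\mathrm H_{k+1})$.

\pfstep{Step~2: Approximate conservation laws}
Write
$$\Lambda=k^N,\qquad\beta=M_{k+1}/M_k,\qquad W=W_k,\qquad e=e_k,\qquad U=v_k(0)=1+o(1).$$
Let $g$ denote any function that is $O(k^{1-N})$ in $L^1$. By \eqref{eq:v} and \eqref{eq:neighbors},
\begin{equation}\label{eq:two.body}
\dot v_k=-\Lambda^{-1}a_kP_k+g,\qquad\beta\dot v_{k+1}=\Lambda^{-1}a_{k+1}P_k+g.
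\end{equation}
Consider $E=v_k^2+\beta v_{k+1}^2+2e/\Lambda$. By \eqref{eq:exact} and \eqref{eq:e}, the terms containing $P_k$ cancel in $\dot E$. Hence $|\dot E|\leq|g|(1+E)$, and
\begin{equation}\label{eq:energy}
v_k^2+\beta v_{k+1}^2+2e/\Lambda=U^2+O(k^{-4}).
\end{equation}
For large $n$ this gives $|v_k|,|v_{k+1}|\leq2$ and $e\leq\Lambda$. It follows that $W,W_{k+1}\ls1$. By (a) and \eqref{eq:geometry}, we get $a_i=1+o(1)$ for $k\leq i\leq k+3$.

The definition of $t_{k+1}$ gives $W_{k+1}\geq\frac12-o(1)$. Then \eqref{eq:K} and $e_{k+1}(0)\leq1$ show that $e_{k+1}\leq C'$, with $C'$ independent of $\bar e$. We fix $\bar e=2C'+1$. This proves (b) and completes \eqref{H2} for $k+1$.

By \eqref{eq:geometry} and \eqref{eq:exact}, we have $|a_k-a_{k+1}||P_k|\ls\ep_k(e+1)$. Adding the equations in \eqref{eq:two.body}, we obtain
\begin{equation}\label{eq:momentum}
v_k+\beta v_{k+1}=U+O\Big(k^{-2}+\ep_k\Lambda^{-1}\int_0^{t^\sharp}e\ud t\Big)=1+o(1).
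\end{equation}
Since $\dot W=v_{k+1}-v_k+o(1)$, equations \eqref{eq:energy} and \eqref{eq:momentum} imply
\begin{equation}\label{eq:speed}
\dot W^2=1-4e/\Lambda+o(1).
\end{equation}

\pfstep{Step~3: The bounce}
Let $b=a_k^2+a_{k+1}^2/\beta=2+o(1)$, so that $|\dot b|\ls\ep_k$. By \eqref{eq:two.body}, we have $\ddot W=\Lambda^{-1}bP_k+O(\ep_k)+g$. Insert the formula \eqref{eq:exact} for $P_k$. An integration by parts and \eqref{B1} give $\int_0^tb\dot W/W\ud t'=O(\log k)$. Therefore
\begin{equation}\label{eq:z}
\dot W=z+o(1),\qquad z(t):=\dot W(0)+\frac{\gamma-1}\Lambda\int_0^t\frac{be}W\ud t'.
\end{equation}
The function $z$ is bounded and non-decreasing, and $z(0)=-1+o(1)$.

On the set $\{e\geq\Lambda/8\}$ we have $W^{-1}\ls\dot z$. By \eqref{eq:speed}, the complement of this set lies in $\{z<-\frac12\}\cup\{z>\frac12\}$. These are two intervals, on each of which $W$ is monotone with $|\dot W|\geq\frac13$. Using $W$ as the variable of integration there, we find
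\begin{equation}\label{eq:W.integrals}
\int_0^{t^\sharp}W^{-1}\ud t\ls\log k,\qquad\int_0^{t^\sharp}W^{\gamma-2}\ud t\ls1.
\end{equation}
Now \eqref{eq:K} gives $K_k\ls1$.

For $t\leq\frac14$ we have $W\geq\frac15$, because $|\dot W|\leq1+o(1)$. For such times $e\ls1$, so $\dot W=-1+o(1)$ by \eqref{eq:speed} and continuity. The last two terms of \eqref{eq:K} are $o(1)$ in $L^1$, and the first is non-negative. Hence $K_k\geq c$ for all $t\geq\frac14$. Since $e\leq\Lambda$, we get $W\gtrsim\Lambda^{-1/(\gamma-1)}$. This proves (c).

By \eqref{eq:W.integrals}, the set $\{W\leq k^{-10}\}$ has measure $O(k^{-10}\log k)$. Outside it, $e\ls W^{1-\gamma}\leq k^{-10}\Lambda$. So \eqref{eq:momentum} improves to
\begin{equation}\label{eq:momentum.2}
v_k+\beta v_{k+1}=U+O(k^{-2}).
\end{equation}
Let $s=\sup\{t<t^\sharp:z(t)<0\}$. Outside the same small set, \eqref{eq:speed} and \eqref{eq:z} show that
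$$(v_k,v_{k+1})=\begin{cases}(1,0)+o(1)&\text{if }t<s,\\(0,1)+o(1)&\text{if }t>s.\end{cases}$$
This gives (d). It also gives $W(t)=W(0)-t+o(1)$ and $W_{k+1}=1+o(1)$ for $t<s$. In particular $s\leq1+o(1)$.

Suppose that $s<t^\sharp$. Then $z(s)=0$, so $e(s)=(\frac14+o(1))\Lambda$. Since $K_k\ls1$, this forces $W(s)=o(1)$ and $s=W(0)+o(1)$. For $t>s$ we then have
$$W(t)=t-s+o(1),\qquad W_{k+1}(t)=1-(t-s)+o(1).$$
In all cases, therefore, $t^\sharp\leq s+\frac12+o(1)\leq2$. Thus our estimates cover all of $I$.

\pfstep{Step~4: The outgoing velocities}
Suppose that $t_{k+1}<T_b$. Then $W_{k+1}(t^\sharp)=\frac12+o(1)$, so Step~3 gives $t_{k+1}=W(0)+\frac12+o(1)$. At this time
$$W=\tfrac12+o(1),\qquad e\ls1,\qquad v_{k+1}-v_k=1+o(1).$$
Insert \eqref{eq:energy} and \eqref{eq:momentum.2} in the identity
$$\beta(v_{k+1}-v_k)^2=(1+\beta)(v_k^2+\beta v_{k+1}^2)-(v_k+\beta v_{k+1})^2.$$
We obtain $v_{k+1}-v_k=U+O(k^{-2})$, and hence
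$$v_k=\frac{1-\beta}{1+\beta}\,U+O(k^{-2}),\qquad v_{k+1}=\frac2{1+\beta}\,U+O(k^{-2}).$$
The first formula and \eqref{eq:ratios} give \eqref{eq:residual}. In $(k+1)$-units the second becomes
$$v_{k+1}=\frac{2\sqrt\beta}{1+\beta}\,U+O(k^{-2})=U+O(k^{-4/3}).$$
This completes \eqref{H1} for $k+1$.
\end{proof}

By induction, Proposition~\ref{prop:collision} applies to every $k\geq n+1$ with $t_k<T_b$.

\section{Estimates for a fixed cell}\label{sec:cell}

Fix $j\geq n$. Throughout this section we use $j$-units. During stage $k\leq j-3$, the cell $C_j$ lies in $D_{k+2}$. Since $\tau_j\leq\tau_k$, Proposition~\ref{prop:collision}(a) gives
\begin{equation}\label{eq:waiting}
\Gamma_j\ls1,\qquad J=1+o(1)\ \text{on }C_j,\qquad a_j=1+o(1)\qquad\text{for }t<t_{j-2}.
\end{equation}
It remains to consider $I_j=[t_{j-2},T_b)$, when this interval is non-empty. We claim that
\begin{equation}\label{eq:remaining}
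|I_j|\ls j^{2/3}.
\end{equation}
Indeed, stage $k$ lasts at most $2\tau_k$ in the original variables. If all the $t_k$ are less than $T_b$, then $T_b=\lim t_k$, because $v_k(t_k)=(1+o(1))V_k\to\infty$. So \eqref{eq:remaining} follows from \eqref{eq:ratios}. On $I_j$ we set
$$f(t)=\frac1{1+t-t_{j-2}}.$$
Then $\dot f=-f^2$, $\ f\gtrsim\ep_j$ and $\int_{I_j}f\ud t\ls\log j$.

\subsection{The volume and the mean pressure}

\begin{proposition}\label{prop:cell}
On $I_j$ we have
$$a_j=1+o(1),\qquad|v_j|+|v_{j+1}|+K_j\ls1,\qquad j^{-N/(\gamma-1)}\ls W_j\ls1,\qquad|P_j|\ls W_j^{-\gamma}.$$
For $t\notin(t_j,t_{j+1})$ we have $W_j\geq\frac25$. Moreover,
\begin{equation}\label{eq:variation}
\int_{I_j}\frac{|\dot W_j|}{W_j}\ud t\ls\log j,\qquad\int_{I_j}\frac{\ep_j(v_j^2+v_{j+1}^2)}{W_jf}\ud t\ls1.
\end{equation}
\end{proposition}

\begin{proof}
The bound on $P_j$ follows from the other pointwise bounds and \eqref{eq:exact}. Up to time $t_{j+1}$, those bounds are contained in Proposition~\ref{prop:collision} with $k=j-2,j-1,j$.

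For $t\geq t_{j+1}$, assumption \eqref{B4} applies to both $P_{j-1}$ and $P_j$. By \eqref{eq:v} and \eqref{eq:remaining}, $v_j$ then changes by $O(j^{2-N})$. Hence \eqref{eq:residual} gives
\begin{equation}\label{eq:drift}
v_j=\big(\tfrac23+o(1)\big)j^{-2/3}\quad\text{for }t\geq t_{j+1},\ j>n,
\end{equation}
while $v_n=0$. By \eqref{eq:geometry}, we still have $a_j=1+o(1)$.

During stage $j+1$ we have $\dot W_j=v_{j+1}+o(1)$. At the start of this stage $W_j=\frac12+o(1)$, or $W_j=1$ if $j=n$. By Proposition~\ref{prop:collision}(d), it follows that $\frac12-o(1)\leq W_j\ls1$ throughout the stage.

For $t\geq t_{j+2}$, we apply \eqref{eq:drift} to both $j$ and $j+1$. The leading terms cancel if $j>n$, so that $\dot W_j=o(1)j^{-2/3}$. If $j=n$, we get $0\leq\dot W_n\ls n^{-2/3}$. In both cases \eqref{eq:remaining} gives $\frac25\leq W_j\ls1$. Integrating \eqref{eq:K} from $t_{j+1}$ now yields $K_j\ls1$.

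For \eqref{eq:variation}, split $I_j$ at $t_{j+2}$. The first part has bounded length, and the integral of $W_j^{-1}$ over it is $O(\log j)$ by Proposition~\ref{prop:collision}(c). On the second part, use $|v_j|+|v_{j+1}|\ls j^{-2/3}$ and \eqref{eq:remaining}.
\end{proof}

\subsection{The shells stay thin}

\begin{proposition}\label{prop:thin}
On $S_j$ we have $J\ls j^C$ for all $t\in I_j$.
\end{proposition}

\begin{proof}
For $i=j-1,j$, let
$$q_i=(\gamma-1)\frac{e_i}{W_i}\geq0,\qquad\delta_i=\frac{\dot W_i}{W_i},$$
so that $P_i=q_i-\nu\delta_i$. If $j=n$, the index $n-1$ is to be read as $n$. All integrals below are over subintervals of $I_j$ that start at $t_{j-2}$.

\pfstep{Step~1: The variation of the pressure in the gaps}
By \eqref{eq:e},
$$\dot q_i=-\gamma q_i\delta_i+(\gamma-1)\nu\delta_i^2+O\Big(\frac{\ep_i(v_i^2+v_{i+1}^2)}{W_i}\Big)+\NN.$$
Divide by $q_i+f$ and integrate. Proposition~\ref{prop:cell} gives $q_i\ls j^C$, so
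$$\int\frac{\dot q_i}{q_i+f}\ud t=\big[\log(q_i+f)\big]+\int\frac{f^2}{q_i+f}\ud t=O(\log j).$$
By \eqref{eq:variation}, every term on the right side, except the one with $\delta_i^2$, contributes $O(\log j)$ in $L^1$. The remaining term is non-negative, so it obeys the same bound. Therefore
\begin{equation}\label{eq:q}
\int\Big(|\delta_i|+\frac{\delta_i^2+|\dot q_i|}{q_i+f}\Big)\ud t\ls\log j.
\end{equation}

\pfstep{Step~2: The enthalpy of a particle}
Follow a particle of $S_j$, with $\theta$ as in Proposition~\ref{prop:chain}. Define
$$\Pi=\theta q_{j-1}+(1-\theta)q_j+f,\qquad H=J\Big(\frac p{\gamma-1}+\Pi\Big),\qquad Z=\Pi-P-8\mu w.$$
The pressure equation and \eqref{eq:Phi} give
$$\dot H=J\big(Zd+12\mu w^2+\dot\Pi\big).$$
Since $\nu d=p-\Pi+Z+8\mu w$, it follows that
\begin{equation}\label{eq:H}
\frac{\dot H}H\leq C\Big(|Z|+\frac{Z^2+w^2+|\dot\Pi|}\Pi\Big).
\end{equation}
By \eqref{eq:shell}, we have $|w|\ls\ep_j|v_j|+|\NN|\ls f+|\NN|$ and
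$$|Z|\ls f+\theta|\delta_{j-1}|+(1-\theta)|\delta_j|+|\NN|.$$
Observe also that
$$\frac1\Pi\leq\frac1f,\qquad\frac\theta\Pi\leq\frac1{q_{j-1}+f},\qquad\frac{1-\theta}\Pi\leq\frac1{q_j+f}.$$
Hence, by \eqref{eq:q}, the integral of the right side of \eqref{eq:H} is $O(\log j)$. At time $t_{j-2}$ we have $H\ls j^C$, by \eqref{eq:waiting} or by the choice of data. So $H\ls j^C$ on $I_j$, and $J\leq H/f\ls j^C$.
\end{proof}

\subsection{Pointwise bounds}

\begin{proposition}\label{prop:pointwise}
On $C_j$ we have $p\ls j^{N_*-1}$ and $|u|\ls j^C$ for all $t\in I_j$. Moreover, $\|\Gamma_j\|_{L^4(I)}\ls j^{N_*-1}$ for every interval $I\subset I_j$ with $|I|\leq1$.
\end{proposition}

\begin{proof}
Integrating $\rd_y(r^2u)=d$ from $X_j$, and using $\nu|d|\leq p+|P|$, we obtain
$$\sup_{C_j}(|u|+|w|)\ls1+e_j+\sup_{C_j}|P|.$$
Proposition~\ref{prop:cell} bounds $e_j$, $|P_{j-1}|$ and $|P_j|$ by $Cj^{N\gamma/(\gamma-1)}$. By Proposition~\ref{prop:chain}, it follows that $|u|\ls j^C$ and
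$$\Big\|\sup_{C_j}(|P|+|w|)\Big\|_{L^4(I)}\ls j^{N\gamma/(\gamma-1)}.$$
Now \eqref{eq:p.upper} and \eqref{eq:remaining} give $p\ls j^{2/3}j^{2N\gamma/(\gamma-1)}\leq j^{N_*-1}$. Since $|\nabla\bu|\ls p+|P|+|w|$, the bound on $\Gamma_j$ follows.
\end{proof}

\section{Concentration of energy}\label{sec:conclusion}

\subsection{Closing the bootstrap}

\begin{proposition}\label{prop:closing}
For $n$ large, \eqref{B1}--\eqref{B4} hold on $[0,T)$. All the times $t_k$ are less than $T$, and $T=\lim_{k\to\infty}t_k<\infty$.
\end{proposition}

\begin{proof}
Suppose that \eqref{B1}--\eqref{B4} hold on $[0,T_b)$ with $0\leq T_b<T$. For large $n$, the estimate \eqref{eq:waiting} and Propositions~\ref{prop:cell}, \ref{prop:thin} and \ref{prop:pointwise} show that they hold with strict inequalities on $[0,T_b]$. If $T_b=0$, this follows directly from the choice of data.

Since $u$ is bounded on $[0,T_b]$, only finitely many $t_k$ lie in this interval. So \eqref{eq:waiting} holds up to time $T_b$ for all large $j$. On a short interval after $T_b$, the Jacobian changes by a factor uniformly close to $1$. This extends the geometric assumptions for all large $j$.

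For the other assumptions, we return to the original variables. The norm in \eqref{B3} is bounded by
$$\tau_j^{3/4}\big\||\nabla\bu|+p\big\|_{L^4_tL^\infty},$$
and the mean pressure in \eqref{B4} is bounded by $C\tau_j\omega_j^{-1/6}\|P\|_{L^6}$. By \eqref{eq:strong}, both tend to zero as $j\to\infty$, uniformly on compact subintervals of $[0,T)$. For the finitely many remaining $j$, all the assumptions extend by continuity. Hence \eqref{B1}--\eqref{B4} hold on $[0,T)$.

Suppose that $t_k<T$ and $t_{k+1}=\infty$ for some $k$. Proposition~\ref{prop:collision} then gives $T\leq t_k+2\tau_k$. It also bounds $\nabla\bu$ on $D_{k+2}$ up to time $T$, while \eqref{B3} controls the finitely many other cells. Thus $\nabla\bu\in L^4(0,T;L^\infty)$, contradicting Lemma~\ref{lem:continuation}.

So all the $t_k$ are less than $T$. They converge because $\sum\tau_k<\infty$. Their limit is $T$ because $v_k(t_k)\to\infty$.
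\end{proof}

\subsection{The behavior at the singular time}

\begin{proposition}\label{prop:concentration}
For $n$ large depending on $\eta$, parts \eqref{part1}--\eqref{part3} of Theorem~\ref{thm:main} hold.
\end{proposition}

\begin{proof}
We use the original variables. During stage $k$ we have $\frac12\tau_{k+1}\leq T-t\ls k^{2/3}\tau_k$. Hence, uniformly in the stage,
\begin{equation}\label{eq:time}
\frac{\log(T-t)}{\log R_k}\to3\quad\text{as }k\to\infty.
\end{equation}

\pfstep{Step~1: Proof of part \eqref{part1}}
The radial stress is $2\mu\rd_ru+\lambda d-p=-P-4\mu w$. Therefore
$$\frac{\mathrm d}{\mathrm dt}\int_{r\leq X_k}\EE\ud y=a_kv_k\,(P+4\mu w)\big|_{r=X_k}.$$
The sphere $r=X_k$ belongs to $G_{k-1}$. By \eqref{eq:gap} and Proposition~\ref{prop:cell}, the right side is $O(1)$ in $k$-units during stage $k$. The unit of energy is $k^{-N}$, so the integral changes by $O(k^{-N})$ during the stage.

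By \eqref{eq:shell} and Proposition~\ref{prop:collision}(d), there is a time in $[t_k,t_k+\frac14\tau_k]$ at which $u=-(1+o(1))V_k$ on all of $S_k$. At that time the kinetic energy of $S_k$ is $\frac12+o(1)$. Thus
$$\int_{r\leq2R_k}\EE(t)\ud y\geq\tfrac12-o(1)\quad\text{for all }t\in[t_k,t_{k+1}].$$
The total energy is $\frac12+o(1)$ by Lemma~\ref{lem:data}. If $\sigma<\frac13$, then \eqref{eq:time} gives $2R_k\leq(T-t)^\sigma$ for large $k$. This proves part \eqref{part1}.

\pfstep{Step~2: Proof of part \eqref{part2}}
By \eqref{B1}, a compact subset of $\overline B\setminus\{0\}$ is covered by a fixed finite family of cells. For each cell, $\Gamma_j\in L^4(0,T)$ by \eqref{B3}, and $\sup_{C_j}|\dot u|\in L^2(0,T)$ by Proposition~\ref{prop:local} and \eqref{eq:A.sup}.

Hence $r$, $\log J$, $p$ and $u$ converge along particle paths as $t\to T$, uniformly in each cell. The flow maps are uniformly bi-Lipschitz on each cell. So $(\rho,\bu,p)$ converges locally uniformly away from the origin. Since the total energy is conserved, $\EE(t)\ud x$ converges to $\EE(T)\ud x$ plus a multiple of $\delta_0$. Part \eqref{part1} bounds this multiple from below.

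\pfstep{Step~3: Proof of part \eqref{part3}}
During stage $k$, Proposition~\ref{prop:collision}(d) gives $\|\bu\|_{L^\infty}\geq\frac13V_k$. Conversely, $\|\bu\|_{L^\infty}\ls k^CV_k$. This follows from Proposition~\ref{prop:pointwise} on the cells $C_j$ with $j\leq k+2$, and from Proposition~\ref{prop:collision}(a) on $D_{k+2}$. Since $V_k=k^{-N}R_k^{-2}$, the rate follows from \eqref{eq:time}.
\end{proof}

\begin{proposition}\label{prop:density}
If $2\mu+3\lambda>0$, then $\rho$ is bounded on $[0,T)\times B$.
\end{proposition}

\begin{proof}
In this case $\Phi\geq(\lambda+\frac23\mu)d^2\geq cd^2$. Follow a particle of $C_j$ for $t\in I_j$, in $j$-units. Then
$$\frac{\mathrm d}{\mathrm dt}\log\big((p+f)J^\gamma\big)=\frac{(\gamma-1)\Phi+\gamma fd-f^2}{p+f}\geq-Cf.$$
Hence $(p+f)J^\gamma\gtrsim j^{-C}$, and Proposition~\ref{prop:pointwise} gives $J\gtrsim j^{-C}$. For earlier times this bound follows from \eqref{eq:waiting}. By \eqref{eq:rho0}, we conclude that $\rho\ls j^Ch_j^{-1}R_j$ on $C_j$ in the original variables. The right side is bounded uniformly in $j$.
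\end{proof}

Theorem~\ref{thm:main} follows from Lemma~\ref{lem:data}, Propositions~\ref{prop:closing}--\ref{prop:density} and the scaling \eqref{eq:scaling}.

\begin{thebibliography}{99}

\bibitem{Atk} D.~Atkinson. Losing energy in classical, relativistic and quantum mechanics. \emph{Stud. Hist. Philos. Modern Phys.} 38 (2007).

\bibitem{BCG} T.~Buckmaster, G.~Cao-Labora and J.~G\'omez-Serrano. Smooth imploding solutions for 3D compressible fluids. \emph{Forum Math. Pi} 13 (2025).

\bibitem{CGSS} G.~Cao-Labora, J.~G\'omez-Serrano, J.~Shi and G.~Staffilani. Non-radial implosion for compressible Euler and Navier--Stokes in $\mathbb T^3$ and $\R^3$. arXiv:2310.05325.

\bibitem{CW} D.~Chae and J.~Wolf. Energy concentrations and Type~I blow-up for the 3D Euler equations. \emph{Comm. Math. Phys.} 376 (2020).

\bibitem{CHZ} G.-Q.~G.~Chen, Y.~Huang and S.~Zhu. Global spherically symmetric solutions of the multidimensional full compressible Navier--Stokes equations with large data. arXiv:2208.05094.

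\bibitem{CLZ} G.-Q.~G.~Chen, L.~Liu and S.~Zhu. Development of implosions of solutions to the three-dimensional degenerate compressible Navier--Stokes equations. arXiv:2603.10141.

\bibitem{CSV} J.~Chen, S.~Shkoller and V.~Vicol. Smooth and stable Euler implosions. arXiv:2605.00808.

\bibitem{CK} Y.~Cho and H.~Kim. Existence results for viscous polytropic fluids with vacuum. \emph{J. Differential Equations} 228 (2006), 377--411.

\bibitem{HH} J.~B.~Hart and R.~B.~Herrmann. Energy transfer in one-dimensional collisions of many objects. \emph{Amer. J. Phys.} 36 (1968).

\bibitem{Hoff} D.~Hoff. Global solutions of the Navier--Stokes equations for multidimensional compressible flow with discontinuous initial data. \emph{J. Differential Equations} 120 (1995).

\bibitem{HJ} D.~Hoff and H.~K.~Jenssen. Symmetric nonbarotropic flows with large data and forces. \emph{Arch. Ration. Mech. Anal.} 173 (2004).

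\bibitem{Hu} X.~Hu. Hausdorff dimension of concentration for isentropic compressible Navier--Stokes equations. \emph{Arch. Ration. Mech. Anal.} 234 (2019).

\bibitem{Hua} H.~Huang. Full-tail dynamical rigidity forced by atomic Navier--Stokes energy concentration. arXiv:2608.04138.

\bibitem{HX} X.~Huang and Z.~Xin. On formation of singularity for non-isentropic Navier--Stokes equations without heat-conductivity. arXiv:1501.06291.

\bibitem{Full} \emph{Implosion for the three-dimensional full compressible Navier--Stokes equations}. Preprint, arXiv:2612.07259.

\bibitem{Jen} H.~K.~Jenssen. Cumulative Euler flows. arXiv:2604.22073.

\bibitem{LS} T.~M.~Leslie and R.~Shvydkoy. The energy measure for the Euler and Navier--Stokes equations. \emph{Arch. Ration. Mech. Anal.} 230 (2018).

\bibitem{MRRS} F.~Merle, P.~Rapha\"el, I.~Rodnianski and J.~Szeftel. On the implosion of a compressible fluid I, II. \emph{Ann. of Math.} 196 (2022).

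\bibitem{PW} P.~I.~Plotnikov and W.~Weigant. Isothermal Navier--Stokes equations and Radon transform. \emph{SIAM J. Math. Anal.} 47 (2015).

\bibitem{SWWZ} F.~Shao, D.~Wei, S.~Wang and Z.~Zhang. Blow-up of the 3-D compressible Navier--Stokes equations for monatomic gases. arXiv:2501.15701.

\bibitem{Shv} R.~Shvydkoy. A study of energy concentration and drain in incompressible fluids. \emph{Nonlinearity} 26 (2013).

\bibitem{Tao} T.~Tao. Finite time blowup for an averaged three-dimensional Navier--Stokes equation. \emph{J. Amer. Math. Soc.} 29 (2016).

\bibitem{Xin} Z.~Xin. Blowup of smooth solutions to the compressible Navier--Stokes equation with compact density. \emph{Comm. Pure Appl. Math.} 51 (1998).

\bibitem{XY} Z.~Xin and W.~Yan. On blowup of classical solutions to the compressible Navier--Stokes equations. \emph{Comm. Math. Phys.} 321 (2013).

\bibitem{Zab} E.~I.~Zababakhin. Shock waves in layered systems. \emph{Soviet Phys. JETP} 22 (1966).

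\bibitem{Zho} X.~Zhong. On formation of singularity of the full compressible magnetohydrodynamic equations with zero heat conduction. arXiv:1705.06606.

\end{thebibliography}
\end{document}
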